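\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\U}{\mathbb U}
\newcommand{\HH}{\mathbb H}
\newcommand{\St}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\mathrm d}
\newcommand{\Gr}{\mathsf G}
\newcommand{\Po}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Multiple SLE, Quadratic Differentials and Twisted Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $\kappa\in(0,4)$ and consider multiple $N$-$\SLE_\kappa$ in the unit disc with an arbitrary link pattern. The curves define a height function with values in the dual tree of the pattern. We determine its fluctuations as $N\to\infty$. First, for all link patterns and all positions of the marked points, the height function stays within $C(\log N)^6$ of a deterministic harmonic map. The Hopf differential of this map defines a branched double cover of the disc. We then prove that the fluctuations converge, without rescaling, to the odd Gaussian free field on this cover, with covariance $\kappa/(4\pi^2)$ times the twisted Green function. In general the limit is identified modulo harmonic functions. It is identified completely for networks, in which the marked points gather at finitely many boundary points. The proof is based on the resampling property and uses no coupling of the curves with a free field. The case $\kappa=3$ describes critical Ising interfaces conditioned on their link pattern.
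\end{abstract}

\tableofcontents

\section{Introduction}
The Schramm--Loewner evolution (SLE) was introduced in \cite{Sch00} to describe a single interface of a critical planar model. If the boundary condition changes at $2N$ points, there are $N$ interfaces. The corresponding continuum object is multiple SLE, in which each curve is a chordal SLE given the others. It was constructed in \cite{KL,PW}. It is characterised by this resampling property, and it is the scaling limit of Ising interfaces \cite{BPW}.

In \cite{Liu}, Liu studied a variant in which the curves end freely on a boundary arc. They are built there as flow lines of a Gaussian free field (GFF) \cite{MS}, and their alternate endpoints form a $\beta$-Jacobi ensemble with $\beta=8/\kappa$. That paper suggests that the central limit theorem for $\beta$-ensembles is tied to the field. This raises a basic question. In the flow line construction the GFF is an input, and for $\kappa\neq4$ the construction is available only for special configurations. Do the curves themselves produce a GFF when $N\to\infty$, whatever their topology?

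The limit $N\to\infty$ was studied in \cite{dMS,dMHS,HK} for curves growing towards a common point. These works describe the hull of the curves by a complex Burgers equation, but not the curves inside it. Quadratic differentials appear in \cite{dMHS}. The limit $\kappa\to0$ with $N$ fixed was found in \cite{PWa}. GFF fluctuations are known for dimers \cite{Ken}, for the $\beta$-Jacobi corners process \cite{BG} and for the Airy$_\beta$ line ensemble \cite{GZ}, where exact formulas are available.

In this paper we answer the question for arbitrary link patterns. The field that appears is in general not the GFF in the disc. It changes sign around each point at which three families of curves meet.

\subsection{Multiple $N$-$\SLE_\kappa$ and its height function}
Fix $\kappa\in(0,4)$ and set
\[a:=1-\kappa/4.\]
Take $2N$ distinct marked points on the boundary of the unit disc $\U$, and a link pattern $\alpha$, that is, a non-crossing pairing of these points. Multiple $N$-$\SLE_\kappa$ is the unique law on disjoint simple curves $(\gamma_e)_{e\in\alpha}$, with $\gamma_e$ joining the two points of $e$, that has the following property. Given the other curves, $\gamma_e$ is a chordal $\SLE_\kappa$ in the component $D_e$ of their complement that contains it.

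The curves cut $\U$ into $N+1$ faces. The \emph{dual tree} $T$ has a vertex $v$ for each face $S_v$ and an edge of length one for each link. It depends only on $\alpha$, and we regard it as a metric space $(T,d)$. Let $v(z)$ be the face containing $z$. If all links are nested, then $T$ is a path and $v(z)$ counts the curves on one side of $z$.

We interpolate $v$ inside the faces. For $z\in S_v$, let $\omega_{v,e}(z)$ be the harmonic measure of $\gamma_e$ in $S_v$ seen from $z$. If $\omega_{v,e}(z)>1/2$ for some $e$, let $V(z)$ be the point of the edge $e$ at distance $a(\omega_{v,e}(z)-1/2)$ from $v$. Otherwise let $V(z)=v$. On $\gamma_e$, both $v$ and $V$ are defined as the midpoint of $e$. Thus $d(V,v)<1/2$.

Each unmarked boundary point $x$ lies on a deterministic face $b(x)$. Let $H=H_N:\U\to T$ be the harmonic map with boundary values $b$, and let $q_N(z)\ud z^2$ be its Hopf differential (see Section~\ref{sec:harm}). The function $q_N$ is holomorphic, and the level lines of $H$ are its trajectories, as in the Hubbard--Masur theorem \cite{HM,Wolf}.

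\begin{theorem}\label{thm:rigid}
For every $M\ge1$ there is $C=C(\kappa,M)$ such that the following holds for all $N\ge2$, all marked points and all link patterns. With probability at least $1-N^{-M}$,
\[d(V(z),H(z))\le C(\log N)^6\qquad\text{for all }|z|\le 1-N^{-M}.\]
\end{theorem}

Let $\Sigma_N$ be the Riemann surface of $\sqrt{q_N}$, a branched double cover of $\U$. A function on $\Sigma_N$ is \emph{odd} if it takes opposite values on the two sheets. For almost every $z$, a choice of $\sqrt{q_N(z)}$ orients the edge containing $H(z)$, in the direction in which $\Re\int\sqrt{q_N}$ increases. The \emph{height function} is the odd function
\[h_N:=\pm\, d(V,H),\]
with the sign $+$ when $V(z)$ lies ahead of $H(z)$. The product of two odd functions is a function on $\U$, and we write $(h,\rho)=\int_\U h\rho$.

The functions $N^{-2}q_N$ are locally bounded. Along any sequence of link patterns and marked points we may therefore pass to a subsequence such that
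\begin{equation}\label{eq:q}
N^{-2}q_N\to q\quad\text{locally uniformly in }\U.
\end{equation}

\begin{theorem}\label{thm:local}
Assume \eqref{eq:q}, and let $K\subset\U$ be a compact set in which all zeros of $q$ are simple. Let $f_N$ be odd functions on $\Sigma_N$, supported above $K$ and $C^2$ away from the zeros of $q_N$. Suppose that
\[|\nabla^kf_N(z)|\le C\big(1\wedge\dist(z,\{q_N=0\})\big)^{1/2-k}\quad(k=0,1,2),\qquad \int_\U|\nabla f_N|^2\to\sigma^2 .\]
Then $(h_N,\Delta f_N)$ converges in law to a centred Gaussian variable with variance $\frac{\kappa}{2\pi}\sigma^2$.
\end{theorem}

These bounds are the ones satisfied by smooth odd functions on the cover, so the support of $f_N$ may contain branch points. The theorem says that $h_N$ converges to an odd GFF, modulo odd harmonic functions on the cover.

The harmonic part can be determined for \emph{networks}. By this we mean that there are points $y_1,\dots,y_m\in\partial\U$, with $m\geq2$, and a constant $c>0$, such that:
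\begin{itemize}
\item every marked point is within distance $N^{-c}$ of some $y_i$;
\item each of the $m$ long arcs between these clusters belongs to a face which is a leaf of $T$, at distance at least $cN$ from all vertices of degree three or more.
\end{itemize}
An example is given by any triangulation of the polygon $y_1\dots y_m$ in which each side and each diagonal carries a positive fraction of the curves.

For a network, $q$ has finitely many zeros in $\U$. Let $\Sigma$ be the Riemann surface of $\sqrt q$, let $w\mapsto w^*$ exchange its sheets, and let $G_\Sigma(z,w)\sim-\log|z-w|$ be its Dirichlet Green function. The \emph{twisted Green function} is
\[G^{\rm tw}(z,w):=G_\Sigma(z,w)-G_\Sigma(z,w^*).\]
Above a compact set that avoids the zeros of $q$, we identify $\Sigma_N$ with $\Sigma$ by means of \eqref{eq:q}.

\begin{theorem}\label{thm:network}
Consider a sequence of networks satisfying \eqref{eq:q}, and suppose that the zeros of $q$ are simple. Let $\rho$ be a smooth odd function on $\Sigma$ with compact support away from the branch points. Then $(h_N,\rho)-\E(h_N,\rho)$ converges in law to a centred Gaussian variable with variance
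\[\frac{\kappa}{4\pi^2}\iint_{\U\times\U}\rho(z)\,G^{\rm tw}(z,w)\,\rho(w)\,\ud z\,\ud w .\]
\end{theorem}

By linearity, the convergence in both theorems holds jointly for finitely many test functions.

For example, put three clusters at the cube roots of unity and join each pair by $N/3$ curves. Then $q(z)=-4\pi^{-2}z(1-z^3)^{-2}$. Writing $s=\sqrt z$ and $t=\sqrt w$, the limiting covariance is
\[\frac{\kappa}{4\pi^2}\log\left|\frac{(s+t)(1-s\bar t)}{(s-t)(1+s\bar t)}\right|.\]

The constant agrees with the relation $\beta=8/\kappa$ of \cite{Liu}. By \cite{Kil}, the Gaussian fluctuation of twice the counting function of a $\beta$-Jacobi ensemble has variance $4(\pi^2\beta)^{-1}\log N=\kappa(2\pi^2)^{-1}\log N$ to leading order. This is the variance of a field with our normalisation on a Neumann arc, at resolution $1/N$. The comparison is only a check, since our theorems do not treat free arcs.

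Two other limitations should be noted. The fluctuation results concern the interpolated function $V$. We expect the bounded difference between $V$ and $v$ to average out, but we do not prove this. Also, when the marked points are spread along the boundary, we do not determine the harmonic part left open by Theorem~\ref{thm:local}.

The proofs rest on one identity, Lemma~\ref{lem:flux}. It writes the Laplacian of a convex function of the height as a positive measure plus one term for each curve, and each such term is centred given the other curves. The identity is then used in the way loop equations are used for $\beta$-ensembles \cite{Joh}. It gives first an exponential bound and then Gaussian integration by parts.

\subsection{Critical Ising model}
Consider the critical Ising model on lattice approximations of $\U$, with boundary conditions that alternate between $+$ and $-$ at the $2N$ marked points. Given that the interfaces form the link pattern $\alpha$, they converge to multiple $N$-$\SLE_3$ as the mesh tends to zero \cite{BPW}. Theorems~\ref{thm:rigid}--\ref{thm:network} apply to this scaling limit with $a=1/4$. In particular, a large network of critical Ising interfaces has Gaussian fluctuations with covariance $\frac{3}{4\pi^2}G^{\rm tw}$.

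\section{Preliminaries}
\subsection{Loewner chains and SLE}
Chordal $\SLE_\kappa$ in $\HH$ from $0$ to $\infty$ is the curve $\gamma$ whose Loewner maps satisfy $\partial_tg_t=2/(g_t-W_t)$, where $W_t=\sqrt\kappa B_t$. For $\kappa<4$ it is simple and meets $\R$ only at $0$. We use the following facts.
\begin{itemize}
\item[(S1)] The time reversal of $\gamma$ is a chordal $\SLE_\kappa$ \cite{Zhan}.
\item[(S2)] The curve separates $e^{iy}$ from $\R_+$ with probability $O(y^{8/\kappa-1})$ \cite{Sch01}.
\item[(S3)] After first hitting the unit circle, $\gamma$ returns to the circle of radius $e^{-s}$ with probability $O(e^{-cs})$ \cite{FL}. For fixed $z\in\HH$, the variable $\log\dist(z,\gamma)$ has moments of all orders \cite{RS}.
\item[(S4)] Let $\Psi$ map the component to the right of $\gamma$ conformally onto $\HH$, fixing $0,1,\infty$. Then $\Psi'(1)\in L^p$ for $p<8/\kappa-1$, and
\[\E\Psi'(1)=c_*:=\frac{8-\kappa}{4-\kappa}=\frac{1+a}{a}.\]
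This is \cite[Theorem 1.1]{AHS} with $\rho_\pm=0$. For the first moment, the shift equation of the double gamma function reduces that formula to $\Gamma(1-\frac\kappa4)\Gamma(3-\frac\kappa4)/\Gamma(2-\frac\kappa4)^2$.
\item[(S5)] In multiple SLE, given one curve, the curves on each of its sides form a multiple SLE. The law of a pair $(\gamma_{e'},\gamma_e)$ has a bounded density with respect to the following law: sample $\gamma_{e'}$ as a chordal SLE, and then $\gamma_e$ as a chordal SLE in the appropriate component of its complement. The bound may depend on the marked points. This follows by applying the cascade relation of \cite{PW} twice, together with the bound on pure partition functions in \cite[Theorem 1.1]{PW} and the monotonicity of the boundary Poisson kernel.
\end{itemize}

\subsection{Harmonic maps into trees}\label{sec:harm}
A map into $T$ is harmonic if it locally minimises the Dirichlet energy. We use the following standard facts \cite{GS,KS,Wolf,FW}.

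The Dirichlet problem has a unique solution for Lipschitz boundary data, and the squared distance between two harmonic maps is subharmonic. By approximation, there is a unique harmonic map $H$ which tends to $b$ at the unmarked boundary points. It is conformally invariant. For $p\in T$ the function $d(H,p)$ is subharmonic, so it is bounded by the harmonic extension of $d(b,p)$.

The Hopf differential $q_N=|H_x|^2-|H_y|^2-2i\langle H_x,H_y\rangle$ is holomorphic. Since $T$ has diameter at most $N$, the interior gradient estimate gives
\begin{equation}\label{eq:grad}
|q_N(z)|^{1/2}=|\nabla H(z)|\le CN/(1-|z|).
\end{equation}
Near a point where $q_N\ne0$ we have $H=\iota\circ\Re\int\sqrt{q_N}$, where $\iota$ is an isometric embedding of an interval into $T$.

This representation holds on all of $B(z,r)$ whenever $|q_N/q_N(z)-1|\le1/10$ on $B(z,2r)$. Indeed, each level line through $B(z,r)$ then meets one fixed transversal segment inside $B(z,2r)$, and $H$ maps that segment to a geodesic. In this case we say that $H$ is \emph{linear} on $B(z,r)$.

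\subsection{Notations}
We write $B(z,r)$ for an open disc and $L:=\log N$. In a Jordan domain $\Omega$, we write $\Po[\cdot]$ for harmonic extension and $\Gr=(-\Delta)^{-1}$ with Dirichlet boundary conditions. The symbols $\E_e$ and $\Cov_e$ denote conditional expectation and covariance given all curves except $\gamma_e$. Positive constants $c,C$ may change from line to line. They never depend on $N$.

\section{Proof of Theorem~\ref{thm:rigid}}
\subsection{One curve in a strip}
Let $\gamma$ be a chordal $\SLE_\kappa$ in $\St=\R\times(0,\pi)$ from $-\infty$ to $+\infty$. Let $S^-$ and $S^+$ be the components below and above it. Let $\psi^\pm:S^\pm\to\St$ be conformal maps fixing both ends, and set
\[\zeta^-(x):=(\psi^-)'(x),\qquad \zeta^+(x):=(\psi^+)'(x+i\pi).\]
Let $\omega(w)$ be the harmonic measure of $\gamma$ seen from $w$. Then $\zeta^\pm/\pi$ is the inward normal derivative of $\omega$ on the two boundary lines. Define
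\[\xi:=a\omega\ \text{ on }S^-,\qquad \xi:=1+a-a\omega\ \text{ on }S^+ .\]

\begin{lemma}\label{lem:one}
\begin{enumerate}
\item We have $\E\zeta^\pm(x)=c_*$, and $\zeta^\pm(x)\in L^p$ for some $p>1$. The variables $\int_0^1\zeta^\pm$ have moments of all orders.
\item We have $\E\xi(w)=(1+a)\Im w/\pi$.
\item We have
\[\lim_{n\to\infty}\Cov\Big(\int_{\Re w-n}^{\Re w+n}(\zeta^--\zeta^+)\,\ud x,\ \xi(w)\Big)=\frac{\kappa}{2a}\,\E\omega(w).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Map $\St$ to $\HH$ by the exponential. The first two assertions of item 1 are (S4). Set $O_t=g_t(0^+)$ and $U_t=O_t-W_t$, and let
\[J_t(x)=\frac{g_t(e^x)-O_t}{g_t(e^x)-W_t},\qquad R_t(x)=\partial_x\log(g_t(e^x)-O_t).\]
As $t$ grows, $R_t(x)$ increases from $1$ to $\zeta^-(x)$. The function
\[Q(J)={}_2F_1\big(1,-\tfrac4\kappa;\tfrac4\kappa;1-J\big)=\big(\tfrac4\kappa-1\big)\int_0^1(1-s)^{4/\kappa-2}(1-s+Js)^{4/\kappa}\,\ud s\]
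is increasing and Lipschitz on $[0,1]$, with $Q(0)=1/c_*$ and $Q(1)=1$. It solves
\[\tfrac\kappa2J(1-J)Q''+\big(\kappa-4-(\kappa-2)J\big)Q'+2Q=0.\]
By It\^o's formula, $R_tQ(J_t)$ is a local martingale with differential $\sqrt\kappa\,U_t^{-1}\partial_x[Q(J_t(x))]\,\ud B_t$. It is dominated by $\zeta^-(x)$. Its limit is at least $\zeta^-(x)/c_*$, and both variables have mean one, so they are equal. Integrating in $x$ gives
\begin{equation}\label{eq:rep}
\int_{x_1}^{x_2}(\zeta^--c_*)\,\ud x=c_*\sqrt\kappa\int_0^\infty\frac{Q(J_t(x_2))-Q(J_t(x_1))}{U_t}\,\ud B_t .
\end{equation}
The Loewner equation also gives
\[I:=\int_0^1\zeta^-=1+2\int_0^\infty\frac{J_t(1)-J_t(0)}{U_t^2}\,\ud t.\]
So for $(x_1,x_2)=(0,1)$ the bracket of \eqref{eq:rep} is at most $CI$. The Burkholder--Davis--Gundy inequality yields $\E|I-c_*|^p\le C_p\E I^{p/2}$, and item 1 follows by induction.

Now fix $w$, and put $y=\Im w$ and $Z_t=g_t(e^w)-W_t$. We use the martingale underlying the coupling of SLE with the GFF \cite{Dub,MS},
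\[\mathfrak m_t=\arg Z_t+a\arg g_t'(e^w),\qquad \ud\mathfrak m_t=-\sqrt\kappa\,\Im(1/Z_t)\,\ud B_t .\]
Its bracket is $\kappa/4$ times the decrease of the log conformal radius at $e^w$. By (S3), it is bounded in every $L^p$.

Let $\theta=\arg(\psi^\pm)'$ on $S^\pm$, normalised to vanish on $\partial\St$. As $t\to\infty$, we have $\arg Z_t\to\pi\one_{S^+}(w)$. Moreover $g_t$, suitably normalised, converges on each side of the curve to $\exp\circ\,\psi^\pm\circ\log$. Hence $\arg g_t'(e^w)\to\Im\psi^\pm(w)+\theta(w)-y$, and
\[\mathfrak m_\infty=\pi\xi(w)+a\theta(w)-ay .\]
By (S1), the law of $\gamma$ is invariant under reflection in the vertical line through $w$. This reflection changes the sign of $\theta(w)$ and preserves the integral in item 3. So $\theta(w)$ is centred and is uncorrelated with that integral. Since $\E\mathfrak m_\infty=y$, item 2 follows.

Finally, we compute the bracket of $\mathfrak m$ with \eqref{eq:rep}, and let $x_1\to-\infty$ and $x_2\to\infty$. For $t>0$ we have $J_t(x_1)\to0$ and $J_t(x_2)\to1$. Also $c_*-1=1/a$, and
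\[\partial_t\arg(g_t(e^w)-O_t)=-2\,\Im(1/Z_t)/U_t\ge0 .\]
By dominated convergence,
\[\Cov\Big(\int_{x_1}^{x_2}\zeta^-,\mathfrak m_\infty\Big)\to\frac{\kappa}{2a}\,\E\big[\pi\omega(w)\one_{S^-}(w)+\pi\one_{S^+}(w)-y\big].\]
By symmetry, the corresponding limit for $\zeta^+$ is
\[-\frac{\kappa}{2a}\,\E\big[\pi\omega(w)\one_{S^+}(w)+\pi\one_{S^-}(w)-(\pi-y)\big].\]
The difference is $\frac{\pi\kappa}{2a}\E\omega(w)$, which proves item 3.
\end{proof}

Say that two curves \emph{differ only over} an interval $I$ if they have common initial and final segments and their remaining parts lie in $I\times(0,\pi)$.

\begin{lemma}\label{lem:loc}
Let $\Phi$ be a bounded function of the curve, and let $\mu$ be a finite measure on $\St$.
\begin{enumerate}
\item Suppose that $|\Phi(\gamma)-\Phi(\gamma')|\le\int e^{-\dist(\Re w,I)}\mu(\ud w)$ whenever $\gamma$ and $\gamma'$ differ only over $I$. Then
\[|\Cov(\zeta^\pm(x),\Phi)|\le C\int e^{-c|x-\Re w|}\mu(\ud w).\]
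\item Suppose that $|\Phi(\gamma)-\Phi(\gamma')|$ is at most the $\mu$-measure of the set of points lying above one curve and below the other. Then, for every bounded integrable $g$,
\[\Big|\Cov\Big(\int g\zeta^\pm,\Phi\Big)\Big|\le C\|g\|_\infty\int\sin(\Im w)\,\mu(\ud w).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider $\zeta=\zeta^-$ and fix $x$. For $n\ge2$, let $\mathcal G_n$ be generated by $\gamma$ up to its first visit to $\{\Re=x-n\}$ and after its last visit to $\{\Re=x+n\}$. Let $\mathcal G_1$ be generated by the whole curve. By the Markov property and (S1), given $\mathcal G_n$, the middle part is a chordal SLE in the doubly slit strip. We claim that
\begin{equation}\label{eq:cond}
\E[\zeta(x')\mid\mathcal G_n]=c_*+O(e^{-n})\qquad(|x'-x|\le1,\ n\ge2),
\end{equation}
with a deterministic error bound.

Let $\chi$ map the slit strip onto $\St$, sending the tips to the two ends. On the rectangle $(x-n,x+n)\times(0,\pi)$, the function $\Im\chi$ is bounded and harmonic, with values $0$ and $\pi$ on the horizontal sides. So $\chi'(x')=1+O(e^{-n})$. Split $\omega$ into the harmonic measures of the middle part and of the slits. The first contributes $c_*\chi'(x')$ to \eqref{eq:cond}. The second is at most the harmonic measure of $\{|\Re-x|\ge n\}$ in $\St$, and contributes $O(e^{-n})$. This proves the claim.

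Let $\gamma^n$ be a conditionally independent copy of $\gamma$ given $\mathcal G_n$. Let $X$ be either $\zeta(x)$ or $\int_x^{x+1}g\zeta$, and put $X_n=\E[X\mid\mathcal G_n]$. Then
\begin{equation}\label{eq:tele}
\Cov(X,\Phi)=\sum_{n\ge1}\E\big[(X_n-X_{n+1})(\Phi(\gamma)-\Phi(\gamma^{n+1}))\big].
\end{equation}
By (S1) and (S3), the curves $\gamma$ and $\gamma^n$ differ only over $[x-n-s,x+n+s]$, except with probability $O(e^{-cs})$.

In case 1, Minkowski's inequality therefore gives, for every $p<\infty$,
\[\|\Phi(\gamma)-\Phi(\gamma^n)\|_p\le C_p\int e^{-c_p(|x-\Re w|-n)_+}\mu(\ud w).\]
In \eqref{eq:tele}, use H\"older's inequality for $n=1$ and \eqref{eq:cond} for $n\ge2$. This proves item 1.

In case 2, the probability that $w$ changes side is at most $Ce^{-c(|x-\Re w|-n)_+}$. By (S2), it is also at most $C(\sin\Im w)^{8/\kappa-1}$. Since $8/\kappa-1>1$, for $p>1$ close to $1$ we get
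\[\|\Phi(\gamma)-\Phi(\gamma^n)\|_p\le C\int\sin(\Im w)\,e^{-c(|x-\Re w|-n)_+}\mu(\ud w).\]
The variable $\int_x^{x+1}\zeta$ has all moments, so we may again use H\"older's inequality for $n=1$. Summing over $x\in\mathbb Z$ proves item 2.
\end{proof}

We record a class of examples. Run a Brownian motion from $w$ until it hits $\gamma\cup\partial\St$. Take a bounded function of its final position and of the side of $\gamma$ on which $w$ lies, which for each side is constant along $\gamma$. Its expectation over the Brownian motion satisfies the hypothesis of item 1 with $\mu=C\delta_w$. This is because the Brownian motion reaches $I\times(0,\pi)$ with probability $O(e^{-\dist(\Re w,I)})$.

In particular, item 1 applies to $\xi(w)$. Since $0\le\xi\le1+a$, Lemma~\ref{lem:one} and H\"older's inequality give a second bound, $C(\sin\Im w)^c$. Combining the two,
\begin{equation}\label{eq:covxi}
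|\Cov(\zeta^\pm(x),\xi(w))|\le C(\sin\Im w)^c\,e^{-c|x-\Re w|}.
\end{equation}

\subsection{The flux identity}
In this subsection we consider multiple SLE in an arbitrary bounded Jordan domain $\Omega$. For each link $e$, call one adjacent face lower and the other upper. Let $\varphi_e:\St\to D_e$ be a conformal map, determined by the other curves, which sends the ends to the endpoints of $\gamma_e$ and for which the lower face corresponds to $S^-$. We obtain objects $\zeta_e^\pm$, $\xi_e$ and $\omega_e$ as above. Set
\[m_e:=\xi_e-(1+a)\Im\varphi_e^{-1}/\pi\quad\text{on }D_e,\]
and $m_e=0$ elsewhere. For $z\in S_v$ and $e\ni v$, a Brownian motion from $z$ must cross $\gamma_e$ to reach the far side of $D_e$. Hence
\begin{equation}\label{eq:small}
|m_e(z)|\le\omega_{v,e}(z),\qquad \sin\Im\varphi_e^{-1}(z)\le\pi\,\omega_{v,e}(z).
\end{equation}

Enlarge $T$ to a tree $T^+$ by attaching one \emph{boundary edge} to each vertex $v$. This edge represents $\partial S_v\cap\partial\Omega$. With this convention $\sum_{e\ni v}\omega_{v,e}=1$ on $S_v$. We extend each $\omega_{v,e}$ by zero outside $S_v$.

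Let $F$ be a $1$-Lipschitz function on the vertices of $T^+$, and let $\sigma_{v,e}$ be its increment from $v$ along $e$. For a link $e$, let $d_e$ be its increment from the lower to the upper face. We call $F$ \emph{convex} if $\sigma_{v,e}+\sigma_{v,e'}\ge0$ for all distinct edges $e,e'$ at each $v\in T$. Distance functions are convex. Define
\[X_F:=F(v)+\frac a2\sum_{e\ni v}\sigma_{v,e}\,\omega_{v,e}\quad\text{on }S_v .\]
Its boundary values $b_F$ are deterministic, and $|b_F-F\circ b|\le1/2$.

On $D_e$, use $\omega_{v,e}=1-\sum_{e'\ne e}\omega_{v,e'}$ in the two faces adjacent to $\gamma_e$. This gives
\begin{equation}\label{eq:X}
X_F=\text{const}+d_e\xi_e+\frac a2\sum_{v\in e}\ \sum_{e'\ni v,\,e'\ne e}(\sigma_{v,e}+\sigma_{v,e'})\,\omega_{v,e'}\quad\text{on }D_e,
\end{equation}
where the constant is deterministic. Each $\omega_{v,e'}$ in this sum is subharmonic in $D_e$, and its Laplacian there is a positive measure on $\gamma_e$. Let $K_F$ be the measure whose restriction to each $\gamma_e$ is the Laplacian of the last term of \eqref{eq:X}. It is linear in $F$, and it is positive when $F$ is convex.

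Finally, for a continuous function $f$ vanishing on $\partial\Omega$, set
\[R_e(f):=\frac a\pi\int_\R\Big[f(\varphi_e(x))\big(\zeta_e^-(x)-c_*\big)-f(\varphi_e(x+i\pi))\big(\zeta_e^+(x)-c_*\big)\Big]\ud x .\]

\begin{lemma}\label{lem:flux}
Let $\rho$ be bounded and let $f=\Gr\rho$. Then
\begin{equation}\label{eq:flux}
(X_F-\Po[b_F],\rho)=\sum_{e\in\alpha}d_e\big[(m_e,\rho)+R_e(f)\big]-K_F(f).
\end{equation}
All terms are integrable, and $\E_e(m_e,\rho)=\E_eR_e(f)=0$.
\end{lemma}
\begin{proof}
Let $u\geq0$ be harmonic on one side of a boundary curve, vanish on that curve, and be extended by zero. Its Laplacian is the weak limit of $\Delta(u-\eps)_+$, so it is conformally invariant. Consequently, the restriction of $\Delta m_e$ to $\partial D_e\cap\Omega$ is the image under $\varphi_e$ of $\frac a\pi(\zeta_e^--c_*)\ud x$ on the lower line and of $-\frac a\pi(\zeta^+_e-c_*)\ud x$ on the upper line. The integral of $f$ against this measure is $R_e(f)$.

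Put $Y=X_F-\sum_ed_em_e$. This function is bounded, is harmonic off the curves, and has boundary values $b_F$. The difference $\xi_e-m_e$ is harmonic in $D_e$. So by \eqref{eq:X}, the function $Y$ extends continuously across the curves, and
\[\Delta Y=K_F-\sum_ed_e\,\Delta m_e|_{\partial D_e\cap\Omega}.\]
Each positive measure involved comes from a bounded function which is subharmonic either in $\Omega$ or, after extension by zero, in a neighbourhood of the curve carrying the measure. Hence it has a bounded Green potential. The Riesz representation gives $(Y-\Po[b_F],\rho)=-\int f\,\Delta Y$, which is \eqref{eq:flux}.

For integrability, it suffices to bound the mean of $\int_{\gamma_{e'}}\Gr|\rho|\,\Delta\omega_{v,e}$ for distinct links $e,e'\ni v$. Removing the other curves increases this quantity, and by (S5) we may then use the two-step law described there. Given $\gamma_{e'}$, Lemma~\ref{lem:one} shows that its mean is $c_*\int\Gr|\rho|\,\Delta u$. Here $u$ is the harmonic measure in $\Omega\setminus\gamma_{e'}$ of an arc of $\partial\Omega$, extended by zero. This function is subharmonic in $\Omega$ with values in $[0,1]$, so the integral is at most $\|\rho\|_1$. The conditional means vanish by Lemma~\ref{lem:one}.
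\end{proof}

\begin{lemma}\label{lem:exp}
Let $p$ be a vertex of $T$. Let $\rho$ be bounded, with $\|\rho\|_1\le2$ and $0\le\Gr\rho\le\Lambda$. Then
\[Z:=\big(d(v(\cdot),p)-\Po[d(b,p)],\ \rho\big)\]
satisfies $\E e^Z\le e^{C(1+\Lambda)}$, where $C$ depends only on $\kappa$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:flux} to $F=d(\cdot,p)$ and $f=\Gr\rho$. Since $K_F(f)\ge0$, the bound \eqref{eq:small} gives $Z\le C+\sum_ed_eR_e(f)$.

Let $t\in[0,1]$. Given the other curves, $Z$ depends on $\gamma_e$ only through the integral of $\rho$ over the upper face. In particular $e^{tZ}$ varies by at most a constant factor. By Lemma~\ref{lem:loc}(2),
\[\big|\E_e[R_e(f)e^{tZ}]\big|\le C\Lambda\,\E_e[e^{tZ}]\int_{D_e}|\rho|\,\sin\Im\varphi_e^{-1}.\]
By \eqref{eq:small}, the sum over $e$ of the last integral is at most $2\pi$. Therefore $\frac{\ud}{\ud t}\E e^{tZ}\le C(1+\Lambda)\E e^{tZ}$, and the lemma follows.
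\end{proof}

\subsection{Comparison with the harmonic map}
We return to $\Omega=\U$. We may assume that $N$ is large.

\begin{lemma}\label{lem:sub}
Fix $M\ge1$. With probability at least $1-N^{-M}$, the following bounds hold for all $|z|\le1-N^{-M}$, all $p\in T$, all $N^{-M}\le r\le(1-|z|)/2$ and all $|z'-z|\le N^{-4M}$:
\begin{align}
d(v(z),v(z'))&\le CL,\label{eq:s1}\\
d(v(z),p)&\le\frac1{\pi r^2}\int_{B(z,r)}d(v(\cdot),p)+CL,\label{eq:s2}\\
d(v(z),p)&\le\Po[d(b,p)](z)+CL.\label{eq:s3}
\end{align}
\end{lemma}
\begin{proof}
Put $\delta=N^{-4M}$. For each point $z_i$ of a grid of mesh $\delta$ in the region considered, let $\rho_i$ be the uniform probability density on $B(z_i,3\delta)$. Then $\Gr\rho_i\le CL$.

Condition on a curve $\gamma_e$ that meets this disc. Apply Lemma~\ref{lem:exp} on each side of $\gamma_e$, with the restriction of $\rho_i$ and with $p$ the face adjacent to $\gamma_e$. The boundary values $d(b,p)$ vanish on $\gamma_e$. By Beurling's estimate, their harmonic extension is at most $CN(\delta N^M)^{1/2}\le C$ on the disc. So $(d(v(\cdot),e),\rho_i)\le CL$, except with probability smaller than any prescribed power of $N$, provided that $C$ is large. We take a union bound over $i$ and $e$.

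If no curve meets $B(z_i,3\delta)$, then $v$ is constant there. Otherwise, for each $z$ in this disc, $v(z)$ lies on an edge whose curve meets the disc. In both cases
\[(d(v(\cdot),v(z)),\rho_i)\le CL\qquad\text{for all }z\in B(z_i,3\delta).\]
This gives \eqref{eq:s1}. It also allows us to replace $d(v(z),p)$ by its $\rho_i$-average.

To obtain \eqref{eq:s3}, apply Lemma~\ref{lem:exp} with $\rho=\rho_i$. To obtain \eqref{eq:s2}, apply it to $\rho_i$ minus the uniform density on $B(z_i,r)$. This function has a nonnegative potential and is orthogonal to harmonic functions. Take a union bound over $i$, over the vertices $p$ and over $r\in\delta\mathbb Z$. Rounding $z$, $r$ and $p$ changes both sides by $O(1)$.
\end{proof}

The next lemma is deterministic. It holds for trees of any complexity, because a holomorphic function of polynomial size has few zeros.

\begin{lemma}\label{lem:radius}
There is a $\frac14$-Lipschitz function $r$ on $\U$, with $\frac{c}{NL}\le\frac{r(z)}{1-|z|}\le\frac14$, which has the following properties. On each disc $B(z,r(z))$, the map $H$ is either linear or has oscillation at most $1$. Moreover,
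\begin{equation}\label{eq:steps}
\int_{|z|\le1-N^{-7}}\frac{\log(1/|z|)}{r(z)^2}\,\ud z\le CL^5 .
\end{equation}
\end{lemma}
\begin{proof}
Cover $\U$ by discs $B(w,s/100)$, where $s=1-|w|$, such that the discs $B(w,s/2)$ have bounded overlap.

If $s^2|q_N|\le1$ on $B(w,s/50)$, then $H$ has oscillation at most $1$ there, and we put $\mathcal Z_w=\emptyset$. Otherwise, let $\mathcal Z_w$ be the set of zeros of $q_N$ in $B(w,s/4)$. By \eqref{eq:grad}, Jensen's formula and the Borel--Carath\'eodory inequality, there are at most $CL$ such zeros, counted with multiplicity, and
\[\frac{q_N'}{q_N}(z)=\sum_{z'\in \mathcal Z_w}\frac1{z-z'}+O(L/s)\qquad\text{on }B(w,s/50).\]

Let $\mathcal Z=\bigcup_w\mathcal Z_w$. For a large constant $C_0$, define
\[r(z)=\frac{\delta(z)}{C_0L},\qquad \delta(z)=\min\Big\{1-|z|,\ \max\Big(\dist(z,\mathcal Z),\frac{1-|z|}{N}\Big)\Big\}.\]
If $\dist(z,\mathcal Z)\le(1-|z|)/N$, the oscillation of $H$ on $B(z,r(z))$ is at most $1$ by \eqref{eq:grad}. Otherwise, either $z$ lies in a disc of the first kind, or $|q_N'/q_N|\le CL/\delta(z)$ on $B(z,2r(z))$. In the latter case $H$ is linear on $B(z,r(z))$.

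The integral of $\delta^{-2}$ over one disc of the cover is $O(L^2)$. There are $O(1/s)$ discs at each dyadic scale $s$, the weight on them is $O(s)$, and there are $O(L)$ scales. Near the origin the weight costs one factor $L$. So the integral of $\log(1/|z|)\delta^{-2}$ is $O(L^3)$, which gives \eqref{eq:steps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Work on the event of Lemma~\ref{lem:sub}, with exponent at least $9$, and put $u=d(v,H)$. We claim that
\begin{equation}\label{eq:mean}
u(z)\le\frac1{\pi r(z)^2}\int_{B(z,r(z))}u+CL\qquad\text{for }|z|\le1-N^{-6}.
\end{equation}
If $H$ is linear on the disc, its image is a segment. Choose an endpoint $p$ of this segment such that $H(z)$ lies between $p$ and $v(z)$. Then $d(H,p)$ is harmonic on the disc. If instead $H$ has oscillation at most $1$, choose $p=H(z)$. In both cases $u\ge d(v,p)-d(H,p)$ everywhere, with equality at $z$. Thus \eqref{eq:mean} follows from \eqref{eq:s2}.

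Keep the curves fixed. Start a walk at $z_0=0$, choose $z_{k+1}$ uniformly in $B(z_k,r(z_k))$, and stop at the first time $\tau$ at which $|z_\tau|>1-N^{-6}$. The mean of the Green potential of $r^{-2}\one_{\{|z|\le1-N^{-7}\}}$ decreases by at least a constant at each step. By \eqref{eq:steps}, the mean of $\tau$ is $O(L^5)$.

Harmonic functions of the walk are martingales. So $z_\tau$ lies within $N^{-3}$ of a marked point with probability $O(N^{-2})$, and in that case we use $u\le N$. Otherwise, for $p=b(z_\tau/|z_\tau|)$ we have $\Po[d(b,p)](z_\tau)\le1$. Then \eqref{eq:s3} and the subharmonicity of $d(H,p)$ give $u(z_\tau)\le CL$. Iterating \eqref{eq:mean} yields $u(0)\le CL^6$.

By conformal invariance the same bound holds at any fixed point, except with probability smaller than any prescribed power of $N$. Take a union bound over a grid of mesh $N^{-4M}$, and use \eqref{eq:s1} and \eqref{eq:grad} between the grid points. Since $d(V,v)<1/2$, the theorem follows.
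\end{proof}

\section{Proof of Theorem~\ref{thm:local} and Theorem~\ref{thm:network}}
In this section constants may depend on the data of the two theorems, and $N$ is large. We write $X\prec Y$ if $|X|\le CL^CY$, and we set
\[r:=L^{-20}.\]
In the setting of Theorem~\ref{thm:local}, let $\mathcal O$ be the set of points of $K$ at distance at least $r$ from the zeros of $q_N$. In the setting of Theorem~\ref{thm:network}, let $\mathcal O$ be the set of points of $\overline\U$ at distance at least $r$ from the points $y_i$ and from those zeros of $q_N$ that converge to zeros of $q$.

\begin{lemma}\label{lem:chart}
There is $c_0>0$ with the following property. For $z\in\mathcal O$, the map $H$ is linear on $B(z,4c_0r)\cap\U$, and $N\prec|\nabla H|$ there. This disc contains no marked point. If it meets $\partial\U$, then the image of $H$ on it ends at the leaf of that boundary arc.
\end{lemma}
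\begin{proof}
On compact subsets of $\U$ the statement follows from \eqref{eq:q} and Hurwitz's theorem, since the zeros are simple.

Consider a network, and let $p$ be the leaf of a long arc. Away from the clusters,
\[d(H,p)\le\Po[d(b,p)]\le CN\,\frac{1-|z|}{\dist(z,\{y_i\})}.\]
So in the region near the arc where this ratio is small, $H$ stays in the unbranched path ending at $p$. There $d(H,p)$ is a nonnegative harmonic function vanishing on the arc. By reflection, $q_N$ extends across the arc and satisfies $|q_N|\le CN^2\dist(z,\{y_i\})^{-2}$. Expanding in an annulus around $y_i$ gives
\[N^{-2}(z-y_i)^2q_N(z)=c_{i,N}+O\big(|z-y_i|+N^{-c}/|z-y_i|\big).\]
The leaves on the two sides of $y_i$ are at distance at least $cN$. Integrating $|\nabla H|$ along the circle $|z-y_i|=N^{-c/2}$ therefore shows that $|c_{i,N}|$ is bounded below.

In particular $q\not\equiv0$, and by Hopf's lemma $q$ has no zero on the open arcs. So $q$ has finitely many zeros in $\U$. On $\mathcal O$ we obtain $|q_N|\ge cN^2r$ and $|q_N'/q_N|\le C/r$, and the lemma follows.
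\end{proof}

Let $f=f_N$ be odd functions on $\Sigma_N$ which are supported above $\mathcal O$, vanish on $\partial\U$, and satisfy
\begin{equation}\label{eq:test}
\|f\|_{C^2}\prec1,\qquad\int_\U|\nabla f|^2\to\sigma^2 .
\end{equation}
Cover $\mathcal O$ by discs $B_j$ of radius $c_0r$ centred in $\mathcal O$, whose number is $\prec1$. We write $kB_j$ for the concentric disc of radius $kc_0r$. Choose a sheet above each $B_j$. A partition of unity splits $f$ into functions $f_j$ supported in $B_j$, which we read on the chosen sheets. Put $\rho_j=-\Delta f_j$, so that $\rho_j\prec1$.

Let $\ell_j$ be a maximal path of $T$ containing $H(4B_j\cap\U)$, extended by the boundary edges at its two leaves. Orient it according to the chosen sheet. Let $\pi_j$ be the arclength coordinate of the nearest-point projection from $T^+$ onto $\ell_j$. Set
\[X_j:=X_{\pi_j},\qquad b_j:=b_{\pi_j},\qquad\eps_j:=X_{d(\cdot,\ell_j)} .\]
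The function $\eps_j$ measures the influence of everything outside $\ell_j$:
\begin{equation}\label{eq:eps}
\eps_j=\frac a2\sum_{e\ni v,\,e\notin\ell_j}\omega_{v,e}\ \text{ on }S_v\text{ if }v\in\ell_j,\qquad \eps_j\ge\frac12\,d(v,\ell_j)\ \text{ on }S_v\text{ if }v\notin\ell_j .
\end{equation}

Let $E$ be the event of Theorem~\ref{thm:rigid}, with $M$ as large as needed. By Lemma~\ref{lem:chart}, there is $\delta\prec1/N$ such that the following holds on $E$.
\begin{itemize}
\item[(E1)] Every disc of radius $\delta$ centred in $3B_j\cap\U$ meets a curve $\gamma_e$ with $e\in\ell_j$, and is contained in none of the domains $D_{e'}$.
\item[(E2)] For each link $e$, the area of $D_e\cap B_j$ is $\prec1/N$.
\end{itemize}
Indeed, on $E$ each domain $D_e$ is contained, up to a boundary layer of width $N^{-M}$, in $\{d(H,e)\le CL^6\}$.

Suppose that (E1) holds, and start a Brownian motion in $2B_j$. By Beurling's estimate, for $s\delta\le c_0r$ it travels a distance $s\delta$ without hitting $\partial\U$ or a curve of $\ell_j$ with probability $O(e^{-cs})$. The same bound holds for the distance it travels before leaving a domain $D_e$.

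\begin{lemma}\label{lem:defect}
For every $M$, the quantities $\sup_{z\in2B_j\cap\U}\E\eps_j(z)$ and $\E|K_{\pi_j}(f_j)|$ are $O(N^{-M})$.
\end{lemma}
\begin{proof}
The function $F=d(\cdot,\ell_j)$ is convex, and $d_e=0$ for $e\in\ell_j$. Condition on the curves of $\ell_j$. All terms of the sum in \eqref{eq:flux} then have conditional mean zero, so the conditional mean of $\eps_j$ is subharmonic. It is at most $N+1$, and it tends to zero on the curves of $\ell_j$ and on the arcs of its two leaves. It is therefore at most $N+1$ times the harmonic measure of the rest of $\partial\U$ in the complement of these curves. On $E$, this harmonic measure is $O(e^{-cr/\delta})$ in $2B_j$. This proves the first bound.

The functions $F\pm\pi_j$ are convex, so $|K_{\pi_j}|\le K_F$. Choose $g\ge|f_j|$ supported in $2B_j$ and vanishing on $\partial\U$, with $\|g\|_{C^2}\prec1$. Since $b_F=0$ on $2B_j\cap\partial\U$, taking expectations in \eqref{eq:flux} gives $\E K_F(g)=\E(\eps_j,\Delta g)$. The second bound now follows from the first.
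\end{proof}

\begin{lemma}\label{lem:stein}
Under \eqref{eq:test}, there are constants $c_N$ such that $(h_N,-\Delta f)-c_N$ converges in law to a centred Gaussian variable with variance $\kappa\sigma^2/(2\pi)$, and its mean tends to zero. In the setting of Theorem~\ref{thm:local} we may take $c_N=0$.
\end{lemma}
\begin{proof}
\emph{Step 1: decomposition.} Let
\[Z:=\sum_j(X_j-\Po[b_j],\rho_j),\qquad c_N:=\sum_j(\Po[b_j]-\pi_j\circ H,\rho_j).\]
The function $\pi_j\circ H$ is harmonic in $B_j$. So $c_N=0$ when the discs do not meet $\partial\U$.

By \eqref{eq:eps} and the definition of $V$, on the chosen sheet above $B_j$ we have
\[|h_N-(X_j-\pi_j\circ H)|\le C\eps_j\]
outside the two leaf faces of $\ell_j$. Inside these two faces the left side is bounded. By Lemma~\ref{lem:defect} and (E2), the difference $(h_N,-\Delta f)-c_N-Z$ tends to zero in $L^1$. It suffices to study $Z$.

Let $d_e^j\in\{0,\pm1\}$ be the increment of $\pi_j$ across $e$. Put
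\[f_e=\sum_jd_e^jf_j,\qquad\rho_e=-\Delta f_e,\qquad\mu_e=\sum_j\int_{D_e}|\rho_j| .\]
By (E2), $\sum_e\E\mu_e^2\prec1/N$. By Lemmas~\ref{lem:flux} and~\ref{lem:defect},
\begin{equation}\label{eq:Z}
Z=\sum_e\big[(m_e,\rho_e)+R_e(f_e)\big]+o(1)\qquad\text{in }L^1 .
\end{equation}
In particular $\E Z\to0$.

\emph{Step 2: linearisation.} Fix $t\in\R$. All estimates below are uniform for bounded $t$. Put $Z_e=\E_eZ$. Resampling $\gamma_e$ changes each $X_j$ only in $D_e$, and by a bounded amount. So $|Z-Z_e|\le C\mu_e$. Since $\E_e(m_e,\rho_e)=0$, it follows that
\[\big|\E_e[(m_e,\rho_e)e^{itZ}]\big|\le C\mu_e^2 .\]

As a function of $\gamma_e$, each $X_j(z)$ belongs, up to an additive constant, to the class of examples described after Lemma~\ref{lem:loc}. Hence the remainder
\[e^{itZ}-e^{itZ_e}\big(1+it(Z-Z_e)\big)\]
satisfies the hypothesis of Lemma~\ref{lem:loc}(1), with a measure of total mass $O(\mu_e^2)$. Its conditional covariance with $R_e(f_e)$ is therefore $\prec\mu_e^2$. From \eqref{eq:Z} we obtain
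\begin{equation}\label{eq:lin}
\E[Ze^{itZ}]=it\sum_e\E\big[e^{itZ_e}\Cov_e(R_e(f_e),Z)\big]+o(1).
\end{equation}

\emph{Step 3: removing the other branches.} On $D_e$, write $X_j=d_e^j\xi_e+\lambda_j$. We claim that there is a function $\lambda_j^0$, independent of $\gamma_e$, such that
\[|\lambda_j-\lambda_j^0|\le C\min(1,\eps_j).\]
If $e\in\ell_j$, this follows from \eqref{eq:X} and \eqref{eq:eps}, with $\lambda_j^0$ constant. If $e\notin\ell_j$, let $\lambda_j^0$ be the function $X_j$ computed after erasing all curves outside $\ell_j$. In a face of $\ell_j$, erasing them changes the harmonic measures by $O(\eps_j)$. In any other face the change is bounded and $\eps_j\ge1/2$. This proves the claim.

Let $z\in D_e$ and $w=\varphi_e^{-1}(z)$. By Lemma~\ref{lem:loc}(1) and H\"older's inequality,
\[|\Cov_e(\zeta_e^\pm(x),\lambda_j(z))|\le C\min\big\{e^{-c|x-\Re w|},\ (\E_e\eps_j(z))^c\big\}.\]
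Integrate in $x$ and $z$, and apply Jensen's inequality and Lemma~\ref{lem:defect}. The total contribution of the functions $\lambda_j$ to \eqref{eq:lin} tends to zero. We may thus replace $Z$ by $(\xi_e,\rho_e)$ inside the covariance.

\emph{Step 4: freezing the test function.} Let $z\in D_e\cap B_j$ and $w=\varphi_e^{-1}(z)$. For $k\in\mathbb Z$, put
\[D=1+|k-\Re w|+\log(1/\sin\Im w).\]
We claim that on $E$,
\begin{equation}\label{eq:osc}
\int_k^{k+1}\big(|\varphi_e(x)-z|+|\varphi_e(x+i\pi)-z|\big)\,\ud x\prec\delta D .
\end{equation}
We may assume that $\delta D$ is much smaller than $r$, since otherwise the bound is trivial. The hyperbolic distance from $w$ to $w'=k+i\pi/2$ is $O(D)$. By (E1) and Koebe's theorem, a hyperbolic geodesic of $D_e$ moves by $O(\delta)$ per unit of hyperbolic length while it stays in $2B_j$. So $|\varphi_e(w')-z|\le C\delta D$. Lebesgue measure on the two unit intervals is at most a constant times harmonic measure from $w'$. By the Beurling bound above, the mean distance from $\varphi_e(w')$ to the exit point of $D_e$ is $O(\delta)$. This proves \eqref{eq:osc}.

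By \eqref{eq:covxi} and \eqref{eq:osc}, in $\Cov_e(R_e(f_e),\xi_e(z))$ we may replace the boundary values of $f_e$ by the constant $f_e(z)$. The error is $\prec\delta$ on $E$, and it is always $\prec1$. Lemma~\ref{lem:one}(3) evaluates the resulting covariance as
\[\frac a\pi\,f_e(z)\,\frac{\kappa}{2a}\,\E_e\omega_e(z)=\frac{\kappa}{2\pi}f_e(z)\,\E_e\omega_e(z).\]
Each point lies in $D_e$ for at most two edges $e$ of each path $\ell_j$. So $\sum_e\int_{D_e}|\rho_e|\prec1$, and the total error tends to zero.

Since $Z_e$ does not depend on $\gamma_e$, we may remove $\E_e$ in front of $\omega_e$. We then replace $Z_e$ by $Z$, with total error $\prec\sum_e\E\mu_e^2$. This gives
\begin{equation}\label{eq:almost}
\E[Ze^{itZ}]=\frac{it\kappa}{2\pi}\,\E\Big[e^{itZ}\sum_{j,k}\int_\U f_j\rho_k\sum_ed_e^jd_e^k\,\omega_e\Big]+o(1),
\end{equation}
where $\omega_e=0$ outside $D_e$.

\emph{Step 5: summation over the curves.} Let $z\in B_j\cap B_k$. Put $s_{jk}=1$ if the two chosen sheets agree at $z$, and $s_{jk}=-1$ otherwise. Both paths $\ell_j$ and $\ell_k$ contain $H(B(z,c_0r)\cap\U)$. This segment extends on each side of $H(z)$ either to a leaf or to a distance much larger than $L^6$. On it, the two orientations differ by the sign $s_{jk}$.

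Hence, on $E$, for $|z|\le1-N^{-M}$ outside the leaf faces of $\ell_j$,
\[\sum_ed_e^jd_e^k\,\omega_e(z)=s_{jk}\sum_{e\in\ell_j}\omega_e(z)=s_{jk}+O(\eps_j(z)).\]
The left side is always bounded by $1$. Moreover,
\[\sum_{j,k}\int_\U s_{jk}f_j\rho_k=(f,-\Delta f)=\int_\U|\nabla f|^2 .\]
By (E2) and Lemma~\ref{lem:defect}, equation \eqref{eq:almost} becomes
\[\E[Ze^{itZ}]=it\,\frac{\kappa\sigma^2}{2\pi}\,\E e^{itZ}+o(1).\]
This is a differential equation for the characteristic function of $Z$. Solving it gives $\E e^{itZ}\to\exp(-\kappa\sigma^2t^2/(4\pi))$, which completes the proof.
\end{proof}

It remains to remove the cut-off at the branch points. Here we use Theorem~\ref{thm:rigid} once more. Let $\chi$ be a smooth function which vanishes within distance $r$ of the points excluded in the definition of $\mathcal O$, equals $1$ beyond distance $2r$, and satisfies $|\nabla^k\chi|\le Cr^{-k}$ for $k\le2$.

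\begin{proof}[Proof of Theorem~\ref{thm:local}]
The bounds on $f_N$ give
\[\|\Delta((1-\chi)f_N)\|_1\le Cr^{1/2},\qquad\int_\U|\nabla((1-\chi)f_N)|^2\le Cr .\]
In particular $\chi f_N$ satisfies \eqref{eq:test}. By Theorem~\ref{thm:rigid} and the bound $|h_N|\le N$,
\[\E\big|(h_N,\Delta((1-\chi)f_N))\big|\le CL^6r^{1/2}=CL^{-4}.\]
The result follows from Lemma~\ref{lem:stein} applied to $\chi f_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Let $\Sigma_N'$ be the double cover of $\U$ branched at those zeros of $q_N$ that converge to zeros of $q$. By Lemma~\ref{lem:chart}, it agrees with $\Sigma_N$ above $\mathcal O$. Let $f_N$ solve $-\Delta f_N=\rho$ on $\Sigma_N'$ with zero boundary values. It is odd, and $|f_N|\le\Gr|\rho|$ by the maximum principle.

Near a branch point $z_0$, the function $f_N$ is odd and harmonic in the coordinate $\sqrt{z-z_0}$. Therefore $|\nabla^kf_N|\le C|z-z_0|^{1/2-k}$. Near $\partial\U$ it extends harmonically by reflection, so its derivatives are bounded there and $|f_N|\le C(1-|z|)$. By normal families and uniqueness for the Dirichlet problem, $f_N$ converges to the Green potential of $\rho$ on $\Sigma$. Consequently
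\[\int_\U|\nabla f_N|^2=(f_N,\rho)\to\sigma^2:=\frac1{2\pi}\iint_{\U\times\U}\rho(z)\,G^{\rm tw}(z,w)\,\rho(w)\,\ud z\,\ud w .\]

The function $\chi f_N$ satisfies \eqref{eq:test} with this value of $\sigma^2$. The difference $\rho+\Delta(\chi f_N)$ is supported where $\chi$ is not locally constant, and its $L^1$ norm is $O(r^{1/2})$. As in the previous proof, Theorem~\ref{thm:rigid} shows that
\[(h_N,\rho)-(h_N,-\Delta(\chi f_N))\to0\quad\text{in }L^1.\]
By Lemma~\ref{lem:stein}, the variable $(h_N,\rho)-c_N$ converges in law to a centred Gaussian with variance $\kappa\sigma^2/(2\pi)$, and its mean tends to zero. We may therefore replace $c_N$ by $\E(h_N,\rho)$. This completes the proof.
\end{proof}

\end{document}
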